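\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Main}{Theorem}

\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\theoremstyle{remark}
\newtheorem{Remark}{Remark}
\newtheorem{Example}{Example}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\saut}{\mathop{\rm SAut}\nolimits}
\newcommand{\out}{\mathop{\rm Out}\nolimits}
\newcommand{\sym}{\mathop{\rm Sym}\nolimits}

\begin{document}

\title[Harmonic maps and actions on uniformly convex spaces]
{Harmonic Maps and Actions of $\aut(F_n)$ and Brin--Thompson Groups
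on Uniformly Convex Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction.}

A countable group has Kazhdan's property (T) exactly when each of its
isometric actions on a Hilbert space has a fixed point.
The corresponding property for other uniformly convex Banach spaces is
much more restrictive.
Property (T) gives fixed points on $L^p$ for $p$ slightly larger than $2$
(see \cite{BFGM}), but every hyperbolic group, Kazhdan or not, acts
properly on $\ell^p$ for large $p$ \cite{Yu}.
Bader, Furman, Gelander and Monod \cite{BFGM} proved that higher-rank
lattices have fixed points on all $L^p$-spaces, $1<p<\infty$, and
conjectured the same for all uniformly convex spaces.
This was confirmed by Lafforgue \cite{Laf} in the non-archimedean case,
by Oppenheim \cite{Opp} for $SL_n(\Z)$, $n\geq 4$, and by
de Laat and de la Salle \cite{LaaSal} for real groups in general.

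Two families of a different origin have since been shown to have
property (T).
For the automorphism group $\aut(F_n)$ of a free group of rank $n\geq 4$,
this was done by computer \cite{KNO, KKN, Nit1}, and Nitsche \cite{Nit2}
later found a proof by hand for large $n$.
Sauer and Schesler \cite{SauSch} extended his method to the Brin--Thompson
groups $nV$ with $n$ large.
All of these proofs depend on the inner product.
They leave open whether the groups have fixed points on $L^p$ for a given
large $p$, let alone on a general uniformly convex space.

Izeki and Nayatani \cite{IzeNay}, following Wang \cite{Wan}, developed a
way of proving fixed-point theorems for targets without an inner product.
They consider the energy of equivariant maps, and use a Bochner-type
formula, in which the convexity of the target contributes a term of known
sign, to show that the gradient of the energy cannot be small unless the
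energy is.
Descent along the gradient then produces a fixed point, and no energy
minimizer has to exist beforehand.
In this paper we carry out this scheme for uniformly convex Banach spaces
and the two families above.
Commutation relations take the place of the spectral gap of the links.
Our first result is the following.

\begin{Main}\label{main1}
Let $X$ be a uniformly convex Banach space.
There is an integer $n_0$, depending only on the modulus of convexity
of $X$, such that for $n\geq n_0$ every isometric action of $\aut(F_n)$
on $X$ has a fixed point.
The same holds for $\out(F_n)$ and for all subgroups of finite index
in these groups.
\end{Main}

In particular, for each $1<p<\infty$, the group $\aut(F_n)$ has the
fixed-point property for $L^p$-spaces once $n$ is large.
Our proof gives no explicit value of $n_0$, and we do not decide whether
one $n$ works for all $X$.
For Brin--Thompson groups no such dependence arises.

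\begin{Main}\label{main2}
For every $n\geq 2$, every isometric action of $nV$ on a uniformly convex
Banach space has a fixed point.
More generally, this holds for every finitely generated twisted
Brin--Thompson group $SV_\Gamma$ with $|S|\geq 2$.
\end{Main}

The restriction $n\geq 2$ is necessary, since Thompson's group $V=1V$ acts
properly on a Hilbert space \cite{Far}.
The groups $nV$ are simple \cite{Bri2} and of type $F_\infty$ \cite{FMWZ}.
Thus there are infinite, finitely presented simple groups with a fixed
point on every uniformly convex space; we know of no earlier example.
By \cite{BelZar}, it also follows that every finitely generated group
embeds quasi-isometrically in a finitely generated simple group with this
property.

Lubotzky and Pak \cite{LubPak} observed that property (T) for $\aut(F_n)$
makes the product replacement graphs of finite groups expanders.
Theorem \ref{main1} gives the vector-valued form of this statement.

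\begin{Main}\label{main3}
Let $X$ be a uniformly convex Banach space.
For every sufficiently large $n$, the connected components of the product
replacement graphs on generating $n$-tuples of all finite groups
form a family of expanders with respect to $X$.
\end{Main}

The work closest to ours is \cite{SauSch}, together with \cite{Nit2},
which we know through the account given in \cite{SauSch}.
We take from these papers the idea of letting the rank tend to infinity,
so that almost all pairs of generators commute and the limiting cocycle
becomes local.
The idempotent maps of \S 5 are the analogues of the affine projections
of \cite{SauSch}, and we obtain them from the same ``absorption'' and
commutator relations.
In a Hilbert space, harmonicity says that a certain inner product is
nonpositive, and orthogonality then forces a sum of vectors to vanish.
In a Banach space this step is not available.
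What remains is one inequality, satisfied by a linear functional along an
orbit (Proposition \ref{inequality}).
We first show that the limiting cocycle is the formal coboundary of a sum
$v^{(1)}+v^{(2)}+\cdots$ of copies of a single vector.
We then use $v$ to find group elements that violate the inequality.
For Brin--Thompson groups there is a further difference.
The parameter tending to infinity is not the dimension $n$, but the number
of pieces into which the Cantor cube is cut.
This does not change the group, which is why Theorem \ref{main2} is uniform
in $X$ and reaches $n=2$.
The duplication argument in Lemma \ref{bounded} is modelled on the mitotic
groups of \cite{BDH}.
Scaling limits of actions have long been used in this subject; see
\cite{Gro, Sha}.

The paper is organized as follows.
In \S 1 we recall the facts on uniformly convex spaces that we need.
In \S 2 we define the energy and show that an action without a fixed point
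has an almost harmonic base point.
In \S 3 we prove a Bochner-type formula (Proposition \ref{bochner}) and pass
to the limit.
In \S 4 we introduce the components of the limiting cocycle and express
harmonicity in terms of them.
We treat $\aut(F_n)$ in \S 5 and the Brin--Thompson groups in \S 6;
these two sections are independent of each other.

Theorems \ref{main1}, \ref{main2} and \ref{main3} appear below as
Theorem \ref{aut_theorem}, Theorem \ref{bt_theorem} and
Corollary \ref{expander}.

\section{Preliminaries on uniformly convex spaces}

All Banach spaces are real.
The {\it modulus of convexity} of $X$ is
$$
\delta_X(\varepsilon)=\inf\bigl\{1-\|x+y\|/2 \bigm|
\|x\|,\|y\|\leq 1,\ \|x-y\|\geq\varepsilon\bigr\},
$$
and $X$ is {\it uniformly convex} if $\delta_X(\varepsilon)>0$ for all
$\varepsilon>0$.
By Day's theorem \cite{Day}, an $\ell^2$-sum of spaces whose moduli are
bounded below by a positive function $\delta$ is uniformly convex, with
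modulus bounded below in terms of $\delta$ alone.

An isometric action of a group $G$ on $X$ is affine.
We write it as
$$
g\cdot x=\pi(g)x+b(g),\qquad b(gh)=b(g)+\pi(g)b(h),
$$
where $\pi$ is a representation by linear isometries.
If $X$ is uniformly convex and an orbit is bounded, then its closed convex
hull contains a fixed point, namely the circumcenter of the orbit relative
to that hull.

As in \cite{BFGM}, we call $X$ {\it ucus} if it is uniformly convex and
uniformly smooth.
This property passes to closed subspaces, duals and ultrapowers.

\begin{Proposition}[{\cite[Proposition 2.3]{BFGM}}]\label{renorm}
Let $X$ be uniformly convex, and let $O$ be a uniformly bounded group of
linear automorphisms of $X$.
Then $X$ has an equivalent $O$-invariant ucus norm.
\end{Proposition}

Taking for $O$ the group of all linear isometries, we see that it suffices
to prove fixed-point theorems for ucus spaces.

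Let $X$ be ucus.
For $x\in X$, let $Jx\in X^*$ be the unique functional with
$\|Jx\|=\|x\|$ and $\langle Jx,x\rangle=\|x\|^2$.
It is the derivative of $\frac12\|\cdot\|^2$ at $x$.
By uniqueness, $J$ is equivariant under linear isometries, and on an
ultrapower it is computed termwise.
Strict convexity gives
\begin{equation}\label{strict}
\|y\|\leq\|x\|\ \Longrightarrow\ \langle Jx,y\rangle\leq\|x\|^2,
\quad\text{with equality only if } y=x.
\end{equation}

The next lemma is the ergodic theorem of Alaoglu and Birkhoff
\cite{AlaBir}.

\begin{Lemma}\label{ergodic}
Let a group $H$ act by linear isometries on a ucus space $X$.
For $x\in X$, the closed convex hull of $Hx$ contains exactly one fixed
vector $P_Hx$.
The map $P_H$ is a linear projection of norm at most one, and $P_Hh=P_H$
for $h\in H$.
Its adjoint is the corresponding projection for the dual representation.
If $\|P_Hx\|=\|x\|$, then $P_Hx=x$.
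\end{Lemma}

\begin{proof}
The element of least norm in the hull is fixed.
Let $X_0$ be the closed span of the vectors $hy-y$.
If $u\in X_0$ is fixed, then the invariant functional $Ju$ annihilates
$X_0$, so $u=0$.
The hull lies in $x+X_0$.
Hence the fixed vector in it is unique, $X=X^H\oplus X_0$, and $P_H$ is the
projection onto the first summand.
Taking annihilators gives the statement on the adjoint.
Finally, $\|P_Hx\|\leq\|(x+P_Hx)/2\|$, and the last assertion follows from
strict convexity.
\end{proof}

Note that an $H$-invariant functional $\varphi$ satisfies
$\varphi\circ P_H=\varphi$, and that $gP_Hg^{-1}=P_{gHg^{-1}}$ for any
linear isometry $g$ of $X$.

\section{Energy of equivariant maps}

In this section we describe the groups to be considered, define the energy,
and choose base points at which its first variation is small.
Let $\N=\{1,2,\dots\}$, and let $\sym$ be the group of finitely supported
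permutations of $\N$.
The following definition is a variant of the $W$-groups of \cite{SauSch}.

\begin{Definition}\label{indexed}
An {\it indexed group} is a group $G$ containing $\sym$, together with
subgroups $G(I)$, for finite $I\subset\N$, which increase with $I$ and
exhaust $G$, and a finite set $\T\subset G(\{1,2\})$, subject to the
following conditions.
\begin{enumerate}
\item[(G1)] $G(I)$ and $G(I')$ commute if $I\cap I'=\emptyset$.
\item[(G2)] $\sym(I)\subset G(I)$, and $\sigma G(I)\sigma^{-1}=G(\sigma I)$
for $\sigma\in\sym$.
\end{enumerate}
For $t\in\T$ and $i\neq j$, put $t_{ij}=\sigma t\sigma^{-1}$, where
$\sigma(1)=i$ and $\sigma(2)=j$.
By (G1) and (G2) this does not depend on $\sigma$.
Put $\bar t=t_{21}$.
\begin{enumerate}
\item[(G3)] $\T$ is closed under $t\mapsto\bar t$.
If $|I|\geq2$, then $G(I)$ is generated by $\sym(I)$ and the elements
$t_{ij}$ with $t\in\T$ and $i,j\in I$.
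\item[(G4)] Every homomorphism $G\longrightarrow\R$ is trivial.
\end{enumerate}
We write $G_N=G(\{1,\dots,N\})$ and $\sym_N=\sym(\{1,\dots,N\})$.
\end{Definition}

\begin{Example}\label{aut_example}
Let $F$ be the free group on $x_1,x_2,\dots$.
Let $G(I)$ be the automorphism group of $\langle x_i\mid i\in I\rangle$,
extended by the identity on the other generators.
Automorphisms are composed from right to left.
The Nielsen transformations are
$$
\rho_{ij}:x_i\mapsto x_ix_j,\qquad \lambda_{ij}:x_i\mapsto x_jx_i,
$$
where the other generators are fixed.
Put $\rho=\rho_{12}$, $\lambda=\lambda_{12}$ and
$\T=\{\rho,\lambda,\bar\rho,\bar\lambda\}$.
Then (G3) is Nielsen's theorem, and (G4) holds because $\aut(F_N)$ has
finite abelianization.
Here $G_N=\aut(F_N)$.
\end{Example}

A second example is given in \S 6.
Let $G$ be an indexed group, and let $G_N$ act isometrically on a ucus
space $X$.
An equivariant map $G_N/\sym_N\longrightarrow X$ is determined by the image
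$y$ of the trivial coset, which can be any point fixed by $\sym_N$.
Its {\it energy} is
$$
E(y)=\frac1{N(N-1)}\sum_{i\neq j}\sum_{t\in\T}\|t_{ij}\cdot y-y\|^2,
$$
where $i,j$ range over $\{1,\dots,N\}$.
The same formula defines a convex $\sym_N$-invariant function on all of $X$.
For $i\neq j$, define a linear functional on $X$ by
\begin{equation}\label{theta}
\theta_{ij}(w)=\sum_{t\in\T}
\bigl\langle Jb(t_{ij}),\,(\pi(t_{ij})-1)w\bigr\rangle.
\end{equation}
Since $\T$ is closed under $t\mapsto\bar t$, we have
$\theta_{ij}=\theta_{ji}$.

\begin{Definition}
The action is {\it almost harmonic} if $\sym_N$ fixes $0$, $E(0)=1$, and
\begin{equation}\label{almost_harmonic}
\Bigl|\sum_{i\neq j}\theta_{ij}(w)\Bigr|\leq\|w\|
\quad\text{for all } w\in X.
\end{equation}
\end{Definition}

For such an action, $\sum_{t}\|b(t_{ij})\|^2=1$ for every pair $(i,j)$.
The following proposition plays the role of the gradient flow argument
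in \cite[\S 4]{IzeNay}.

\begin{Proposition}\label{first_variation}
If $G_N$ has an isometric action on a ucus space $X$ without a fixed point,
then it has an almost harmonic action on $X$.
\end{Proposition}

\begin{proof}
The points fixed by $\sym_N$ form a nonempty closed affine subspace.
By Ekeland's variational principle \cite{Eke}, it contains a point $o$
such that
\begin{equation}\label{ekeland}
\sqrt{E(y)}\geq\sqrt{E(o)}-N^{-2}\|y-o\|
\end{equation}
for all $y$ in this subspace.
Replacing a point $y\in X$ by the average of its $\sym_N$-orbit increases
neither $E(y)$ nor $\|y-o\|$.
Hence \eqref{ekeland} holds for all $y\in X$.
By (G3), $E(o)>0$.
After conjugating the action by a translation and a dilation, which
preserves \eqref{ekeland}, we have $o=0$ and $E(0)=1$.
The derivative of $\sqrt E$ at $0$ is then
$\frac1{N(N-1)}\sum_{i\neq j}\theta_{ij}$.
By \eqref{ekeland} its norm is at most $N^{-2}$.
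\end{proof}

\section{Bochner-type formula and the limit action}

We now evaluate the first variation in the direction of a point of the
orbit.
Commuting pairs of elements contribute a term of definite sign, and such
pairs are the great majority.

\begin{Proposition}\label{bochner}
Let $G_N$ act isometrically on a ucus space, and suppose that $\sym_N$
fixes $0$.
Let $I\subset\{1,\dots,N\}$ have $k\leq N-2$ elements, let $h\in G(I)$, and
let $a,c\leq N$ be distinct indices outside $I$.
Put
$$
\kappa(h)=\sum_{t\in\T}\Bigl(\|b(t_{ac})\|^2-
\bigl\langle Jb(t_{ac}),\pi(h)b(t_{ac})\bigr\rangle\Bigr).
$$
Then each summand of $\kappa(h)$ is nonnegative, and
\begin{equation}\label{bochner_formula}
\begin{split}
\sum_{i\neq j}\theta_{ij}(b(h))
={}&\sum_{i,j\in I,\ i\neq j}\theta_{ij}(b(h))
+2(N-k)\sum_{i\in I}\theta_{ia}(b(h))\\
&-(N-k)(N-k-1)\,\kappa(h).
\end{split}
\end{equation}
\end{Proposition}

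\begin{proof}
The first assertion follows from \eqref{strict}.
A permutation $\sigma$ fixing $I$ pointwise commutes with $h$ and fixes $0$,
so $\pi(\sigma)b(h)=b(h)$.
Therefore $\theta_{\sigma i,\sigma j}(b(h))=\theta_{ij}(b(h))$.
Since $h$ commutes with $t_{ac}$, we have
$$
(\pi(t_{ac})-1)b(h)=(\pi(h)-1)b(t_{ac}),
$$
whence $\theta_{ac}(b(h))=-\kappa(h)$.
Sorting the pairs $(i,j)$ by the number of their entries in $I$ gives
\eqref{bochner_formula}.
\end{proof}

\begin{Theorem}\label{limit}
Let $G$ be an indexed group and $X$ a uniformly convex space.
Suppose that, for infinitely many $N$, the group $G_N$ acts isometrically on
$X$ without a fixed point.
Then $G$ has an isometric action on a ucus space $Y$ with the following
properties.
\begin{enumerate}
\item[(i)] $\sym$ fixes $0$, and $\sum_{t\in\T}\|b(t)\|^2=1$.
\item[(ii)] $\pi(h)b(g)=b(g)$ if $h\in G(I)$, $g\in G(I')$ and
$I\cap I'=\emptyset$.
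\item[(iii)] $\sum_{i\in I}\theta_{ia}(b(h))\geq0$ if $h\in G(I)$ and
$a\notin I$.
\item[(iv)] $\pi(G)$ fixes no nonzero vector.
\end{enumerate}
\end{Theorem}

\begin{proof}
By Propositions \ref{renorm} and \ref{first_variation}, we may assume that
$X$ is ucus and that the actions $(\pi_N,b_N)$ are almost harmonic.
A given $g\in G$ is a word in permutations and elements $t_{ij}^{\pm1}$.
For large $N$, the length of this word bounds $\|b_N(g)\|$.
Hence, along a nonprincipal ultrafilter on the set of these $N$, the actions
define an isometric action of $G$ on the ultrapower $Y$ of $X$.
It satisfies (i).

Fix $I$ and $h\in G(I)$.
In the $N$-th action each $\theta_{ij}(b_N(h))$ is bounded independently of
$N$, and so is the left-hand side of \eqref{bochner_formula},
by \eqref{almost_harmonic}.
Therefore
$$
2\sum_{i\in I}\theta_{ia}(b_N(h))=(N-k-1)\,\kappa_N(h)+O(1/N).
$$
Since $\kappa_N(h)\geq0$, we obtain (iii).
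We also obtain $\kappa_N(h)=O(1/N)$, so $\kappa(h)=0$ in the limit.
By \eqref{strict}, $\pi(h)$ fixes $b(t_{ac})$ for all $t\in\T$ and all
distinct $a,c\notin I$.
To prove (ii), enlarge $I'$ if necessary so that $|I'|\geq2$.
The fixed subspace of $\pi(h)$ is invariant under $\pi(G(I'))$, and it
contains the values of $b$ on the generators of $G(I')$ given by (G3).
Hence it contains $b(G(I'))$.

Finally, $P_G\circ b$ is a homomorphism, so it vanishes by (G4).
Replacing $Y$ by the kernel of $P_G$, we obtain (iv) and keep the other
properties.
\end{proof}

We call an action satisfying (i)--(iv) a {\it limit action}.
Our task is to show that the groups of Theorems \ref{main1} and \ref{main2}
have none.

\section{Components of the limiting cocycle}

Let $G$ be an indexed group.
For finite $I\subset\N$, let $G^I$ be the union of the groups $G(I')$ with
$I'\cap I=\emptyset$.
Given a representation $\pi$ of $G$ by linear isometries of a ucus space
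$Y$, let $Y_I$ be the fixed subspace of $G^I$, and let $P_I$ be the
projection onto $Y_I$ given by Lemma \ref{ergodic}.
We abbreviate subscripts, writing for instance $P_{ij}$ for $P_{\{i,j\}}$
and $P_{Aj}$ for $P_{A\cup\{j\}}$.
By (G1), $P_I$ commutes with $\pi(G(I))$.

\begin{Lemma}\label{localization}
Let $w\in Y_{I'}$ and $A=I\cap I'$.
Let $\sigma_1,\sigma_2,\ldots\in\sym$ fix $I$ pointwise, and suppose that the
sets $\sigma_m(I'\setminus I)$ are pairwise disjoint.
Then $\pi(\sigma_m)w$ converges weakly to $P_Iw=P_Aw$.
Consequently,
$$
P_IP_{I'}=P_{I\cap I'},\qquad Y_I\cap Y_{I'}=Y_{I\cap I'}.
$$
\end{Lemma}

\begin{proof}
The vector $\pi(\sigma_m)w$ lies in $Y_{A\cup\sigma_m(I'\setminus I)}$.
Hence each element of $G^A$ fixes it for all large $m$, and any weak cluster
point $z$ of the sequence lies in $Y_A\subset Y_I$.
Since $\sigma_m\in G^I\subset G^A$, the vector $z$ lies in the closed convex
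hulls of both $\pi(G^I)w$ and $\pi(G^A)w$.
Thus $z=P_Iw=P_Aw$.
The last assertions follow, because $P_AP_{I'}=P_A$.
\end{proof}

From now on we consider a limit action of $G$ on $Y$.
Property (ii) says that $b(G(I))\subset Y_I$, and (iv) says that
$P_\emptyset=0$.
Thus $P_IP_{I'}=0$ for disjoint $I$ and $I'$, and for all $y\in Y$,
\begin{equation}\label{affine_rules}
P_I(g\cdot y)=g\cdot P_Iy\quad(g\in G(I)),\qquad
P_I(g\cdot y)=P_Iy\quad(g\in G^I).
\end{equation}

For $w\in Y_1$, put $w^{(i)}=\pi(\sigma)w\in Y_i$, where $\sigma$ is any
permutation with $\sigma(1)=i$.
The {\it $i$-th component} of $y\in Y$ is the vector $y_i\in Y_1$ determined
by $(y_i)^{(i)}=P_iy$.
Let $\ell$ be the restriction of $\theta_{12}$ to $Y_1$.

\begin{Proposition}\label{inequality}
The following hold in any limit action.
\begin{enumerate}
\item[(a)] For $h\in G(I)$, we have $\sum_{i\in I}\ell(b(h)_i)\geq0$.
\item[(b)] For $w\in Y_1$, we have $2\ell(w)=\theta_{12}(w^{(1)}+w^{(2)})$.
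If every $t\in\T$ fixes the point $w^{(1)}+w^{(2)}$, then $\ell(w)=-1/2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(a) Let $i\in I$ and $a\notin I$.
Elements of $G^{\{i,a\}}$ commute with $t_{ia}$, and their linear parts fix
$b(t_{ia})$.
Hence $\theta_{ia}$ is invariant under $\pi(G^{\{i,a\}})$, and
$$
\theta_{ia}(b(h))=\theta_{ia}(P_{ia}b(h))=\theta_{ia}(P_ib(h))
=\ell(b(h)_i).
$$
Now apply property (iii).

(b) The first assertion follows from $\theta_{12}=\theta_{21}$.
If $t$ fixes $p=w^{(1)}+w^{(2)}$, then $(\pi(t)-1)p=-b(t)$.
If this holds for all $t\in\T$, then
$\theta_{12}(p)=-\sum_t\|b(t)\|^2=-1$.
\end{proof}

\section{Automorphism groups of free groups}

In this section $G$ is the indexed group of Example \ref{aut_example}.
We assume that it has a limit action on $Y$, and derive a contradiction.
The first step is to show that a Nielsen transformation carries nothing from
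one of its two indices to the other.

\begin{Lemma}\label{no_transfer}
Let $t\in\T$, and let $i,j$ be distinct indices outside a finite set $A$.
Then
$$
P_{Aj}\,\pi(t_{ij})\,P_{Ai}=P_A.
$$
\end{Lemma}

\begin{proof}
Suppose first that $t\in\{\rho^{\pm1},\lambda^{\pm1}\}$.
For fixed $j$, the elements $t_{ij}$ with different $i$ then commute.
Let $w\in Y_{Ai}$ and $u=P_{Aj}\pi(t_{ij})w$.
Choose distinct indices $i_1,i_2,\dots$ outside $A\cup\{i,j\}$, and let
$w_m\in Y_{Ai_m}$ be the image of $w$ under the transposition $(i\ i_m)$.
Put $g=t_{i_1j}\cdots t_{i_kj}$.
For $m\leq k$, the linear parts of all factors of $g$ other than $t_{i_mj}$
fix $w_m$.
Hence
$$
P_{Aj}\pi(g)w_m=P_{Aj}\pi(t_{i_mj})w_m=u.
$$
Moreover, $P_{Aj}\pi(g)$ fixes $P_Aw$.
Therefore $\|u-P_Aw\|\leq\|w'-P_Aw\|$ for every convex combination $w'$ of
$w_1,\dots,w_k$.
By Lemma \ref{localization}, $w_m$ converges weakly to $P_Aw$, so the
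right-hand side can be made arbitrarily small.
Thus $u=P_Aw$, which proves the identity for these $t$.

This argument applies to any representation of $G$ by linear isometries of a
ucus space.
Apply it to the dual representation and to $t^{-1}$, and take adjoints.
We get $P_{Ai}\pi(t_{ij})P_{Aj}=P_A$, which is the identity for $\bar t$.
\end{proof}

For $t\in\T$, define an affine map $E_t:Y_1\longrightarrow Y_1$ by
$$
E_tw=P_1(t_{1a}\cdot w),\qquad a\neq1.
$$
It does not depend on $a$.
We denote its linear part by $Q_t$.

\begin{Lemma}\label{calculus}
Let $t,s\in\T$.
\begin{enumerate}
\item[(a)] Let $y\in Y_I$, $i\in I$, $a\notin I$ and $y'=t_{ia}\cdot y$.
Then $y'\in Y_{Ia}$, and
$$
y'_i=E_ty_i,\qquad y'_a=E_{\bar t}\,0,\qquad
y'_j=y_j\quad(j\in I\setminus\{i\}).
$$
\item[(b)] Let $1,a,c$ be distinct, $g\in G(\{a,c\})$ and $w\in Y_1$.
Then
$$
P_1(t_{1a}s_{1c}\,g\cdot w)=E_tE_sw.
$$
\item[(c)] If $w\in Y_1$ and $Q_tw=w$, then $\pi(t_{1a})w=w$ for all $a\neq1$.
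\item[(d)] If $u,u'\in Y_1$ and $t$ fixes $u^{(1)}+u'^{(2)}$, then
$E_tu=u$ and $E_{\bar t}\,u'=u'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The space $Y_{Ia}$ is invariant under the affine action of
$G(I\cup\{a\})$.
By \eqref{affine_rules}, $P_jy'=P_jy$ and $P_{ia}y'=t_{ia}\cdot P_iy$.
Applying $P_i$ to the latter equation gives the formula for $y'_i$.
Applying $P_a$ gives the formula for $y'_a$, since
$P_a\pi(t_{ia})P_i=0$ by Lemma \ref{no_transfer}.

(b) For $g=1$ this follows from (a).
In general $g\cdot w=w+b(g)$ with $b(g)\in Y_{ac}$.
Using Lemma \ref{no_transfer} twice, we find
$$
P_1\pi(t_{1a})\pi(s_{1c})b(g)=P_1\pi(t_{1a})P_{1a}\pi(s_{1c})b(g)
=P_1\pi(t_{1a})P_ab(g)=0.
$$

(c) The vector $\pi(t_{1a})w$ has the same norm as its image $w$ under $P_1$.
Apply the last assertion of Lemma \ref{ergodic}.

(d) Apply $P_1$ and $P_2$ to the equation
$t\cdot(u^{(1)}+u'^{(2)})=u^{(1)}+u'^{(2)}$, and use Lemma \ref{no_transfer}.
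\end{proof}

For distinct $1,a,c$, the following relations are checked by evaluating both
sides on $x_1$, $x_a$ and $x_c$:
\begin{align}
\rho_{1a}\rho_{1c}\lambda_{ca}&=\lambda_{ca}\rho_{1c},\label{r1}\\
\rho_{a1}\rho_{c1}\rho_{ac}^{-1}&=\rho_{ac}^{-1}\rho_{c1},\label{r2}\\
\rho_{1a}\lambda_{1c}&=\lambda_{1c}\rho_{1a},\label{r3}\\
\rho_{1a}\rho_{c1}&=\rho_{c1}\rho_{1a}\rho_{ca},\label{r4}\\
\lambda_{1a}\rho_{c1}&=\rho_{ca}\rho_{c1}\lambda_{1a}.\label{r5}
\end{align}
Reversal of words shows that they remain true when the letters $\rho$ and
$\lambda$ are interchanged.
Apply both sides of each relation to $w\in Y_1$ and project by $P_1$.
A factor from $G(\{a,c\})$ can be dropped on the left by
\eqref{affine_rules}, and on the right by Lemma \ref{calculus} (b).
From \eqref{r1}, \eqref{r2} and their mirror images we obtain
\begin{equation}\label{idempotent}
E_t^2=E_t\quad\text{for all } t\in\T.
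\end{equation}
From \eqref{r3}--\eqref{r5} we obtain that $E_\rho$, $E_\lambda$ and
$E_{\bar\rho}$ commute with one another.
Hence these three maps fix the vector
$$
v=E_\lambda E_{\bar\rho}E_\rho\,0\in Y_1.
$$

\begin{Proposition}\label{primitive}
Every $t\in\T$ fixes $v^{(1)}+v^{(2)}$.
In particular, $\ell(v)=-1/2$.
\end{Proposition}

\begin{proof}
By \eqref{r1}, $\rho_{12}\rho_{13}\lambda_{32}=\lambda_{32}\rho_{13}$.
We apply both sides to $0$ and project by $P_{12}$.
Put $p=P_1b(\rho_{13})+P_2b(\lambda_{32})$.
By Lemma \ref{no_transfer} with $A=\{2\}$, the left-hand side gives
$$
\rho_{12}\cdot P_{12}\bigl(b(\rho_{13})+\pi(\rho_{13})b(\lambda_{32})\bigr)
=\rho_{12}\cdot p.
$$
By the same lemma with $A=\{1\}$, the right-hand side gives
$$
P_{12}\bigl(b(\lambda_{32})+\pi(\lambda_{32})b(\rho_{13})\bigr)=p.
$$
Thus $\rho$ fixes $p=(E_\rho0)^{(1)}+(E_{\bar\lambda}0)^{(2)}$.
In the same way, $\lambda$ fixes $(E_\lambda0)^{(1)}+(E_{\bar\rho}0)^{(2)}$.

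By Lemma \ref{calculus} (d), $E_\rho$ fixes $E_\rho0$ and $E_{\bar\rho}$
fixes $E_{\bar\lambda}0$.
Both maps also fix $v$.
Hence $Q_\rho$ fixes $v-E_\rho0$ and $Q_{\bar\rho}$ fixes
$v-E_{\bar\lambda}0$.
By Lemma \ref{calculus} (c), $\pi(\rho)$ fixes both $(v-E_\rho0)^{(1)}$ and
$(v-E_{\bar\lambda}0)^{(2)}$.
It follows that $\rho$ fixes $v^{(1)}+v^{(2)}$.

Similarly, by \eqref{idempotent}, $\pi(\lambda)$ fixes
$(v-E_\lambda0)^{(1)}$, and $\pi(\rho)$ fixes $z=(v-E_{\bar\rho}0)^{(2)}$.
Since $z\in Y_2$, it is also fixed by $\pi(\epsilon)$, where
$\epsilon\in G(\{1\})$ inverts $x_1$.
Now $\epsilon\rho\epsilon=\lambda^{-1}$, so $\pi(\lambda)$ fixes $z$.
Therefore $\lambda$ fixes $v^{(1)}+v^{(2)}$.
Conjugation by the transposition $(1\ 2)$ gives the assertion for $\bar\rho$
and $\bar\lambda$.
The value of $\ell(v)$ comes from Proposition \ref{inequality} (b).
\end{proof}

\begin{Lemma}\label{leaves}
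We have $\ell(E_{\bar\lambda}0)\leq0$.
\end{Lemma}

\begin{proof}
Write $Q=Q_{\bar\lambda}$ and $p=v^{(1)}+v^{(2)}$.
By Proposition \ref{primitive} and Lemma \ref{calculus} (d), $E_{\bar\lambda}$
fixes $v$, so $E_{\bar\lambda}0=v-Qv$.

Let $M$ be the group generated by all $\lambda_{a1}$ and $\lambda_{a2}$ with
$a>2$.
It consists of the automorphisms that multiply finitely many $x_a$, $a>2$,
on the left by words in $x_1,x_2$.
Hence it is normalized by $G(\{1,2\})$, and $P_M$ commutes with
$\pi(G(\{1,2\}))$.

We claim that $P_Mv=Qv$.
By Lemma \ref{localization}, $\pi(\lambda_{a1})v$ converges weakly to $Qv$ as
$a\to\infty$, so $Qv$ lies in the closed convex hull of $\pi(M)v$.
It is fixed by $\pi(\lambda_{a1})$, by \eqref{idempotent} and
Lemma \ref{calculus} (c).
It is fixed by $\pi(\lambda_{a2})$ for $a>2$, because it lies in $Y_1$.
This proves the claim.

Consequently, $q=(E_{\bar\lambda}0)^{(1)}+(E_{\bar\lambda}0)^{(2)}$ equals
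$p-P_Mp$.
For $t\in\T$ we have $(\pi(t)-1)p=-b(t)$, and so
$(\pi(t)-1)q=P_Mb(t)-b(t)$.
By \eqref{strict}, every summand of $\theta_{12}(q)$ is nonpositive.
Since $\theta_{12}(q)=2\ell(E_{\bar\lambda}0)$, the lemma follows.
\end{proof}

\begin{Proposition}\label{aut_none}
The indexed group $G$ has no limit action.
\end{Proposition}

\begin{proof}
For $k\geq2$, choose distinct indices $a_2,\dots,a_k>k+1$, and put
$$
h=\lambda_{2a_2}\cdots\lambda_{ka_k}\,
\rho_{k+1,k}\cdots\rho_{32}\,\rho_{21}.
$$
We compute $b(h)=h\cdot0$ by applying the factors one at a time, starting
from $0\in Y_1$.
Each factor involves one index that has already occurred and one new index,
so Lemma \ref{calculus} (a) applies at every step.
The factor $\rho_{i+1,i}$ applies $E_{\bar\rho}$ to the $i$-th component and
creates the component $E_\rho0$ at $i+1$.
The factor $\lambda_{ia_i}$ applies $E_\lambda$ to the $i$-th component and
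creates the component $E_{\bar\lambda}0$ at $a_i$.
Thus
$$
b(h)_1=E_{\bar\rho}0,\qquad b(h)_{k+1}=E_\rho0,
$$
$$
b(h)_i=v,\qquad b(h)_{a_i}=E_{\bar\lambda}0\qquad(2\leq i\leq k).
$$
By Propositions \ref{inequality} (a) and \ref{primitive} and
Lemma \ref{leaves},
$$
0\leq\ell(E_{\bar\rho}0)+\ell(E_\rho0)-\frac{k-1}2.
$$
This is false for large $k$.
\end{proof}

\begin{Theorem}\label{aut_theorem}
For every function $\delta:(0,2]\longrightarrow(0,1]$ there is an integer
$n_0$ with the following property.
If $n\geq n_0$ and $\Lambda$ is a subgroup of finite index in $\aut(F_n)$ or
$\out(F_n)$, then every isometric action of $\Lambda$ on a Banach space $X$
with $\delta_X\geq\delta$ has a fixed point.
\end{Theorem}

\begin{proof}
Suppose not.
Then for infinitely many $n$, some subgroup of finite index in $\aut(F_n)$
acts without a fixed point on a space with modulus at least $\delta$.
The induced action of $\aut(F_n)$ on a finite $\ell^2$-sum $X_n$ of copies of
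this space has no fixed point either.
Let $X$ be the $\ell^2$-sum of the $X_n$.
It is uniformly convex by Day's theorem.
Letting $\aut(F_n)$ act trivially on the other summands, we obtain an action
on $X$ without a fixed point for each of these $n$.
This contradicts Theorem \ref{limit} and Proposition \ref{aut_none}.
\end{proof}

The {\it product replacement graph} of a finite group $Q$ has as vertices the
generating $n$-tuples of $Q$.
A tuple $(q_1,\dots,q_n)$ is joined to those obtained by replacing one entry
$q_i$ by $q_iq_j^{\pm1}$ or $q_j^{\pm1}q_i$, $j\neq i$.
The connected components are the orbits of the subgroup $\saut(F_n)$, of
index two, generated by the Nielsen transformations.

\begin{Corollary}\label{expander}
Let $X$ be uniformly convex.
For every sufficiently large $n$ there is a constant $C$ such that, for every
component $\mathcal O$ of the product replacement graph of any finite group,
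and every $f:\mathcal O\longrightarrow X$ with mean value $\overline f$,
$$
\sum_{x\in\mathcal O}\|f(x)-\overline f\|^2
\leq C\sum_{x\in\mathcal O}\sum_{y\sim x}\|f(x)-f(y)\|^2.
$$
\end{Corollary}

\begin{proof}
Let $X'$ be the $\ell^2$-sum, over all $\mathcal O$, of the spaces of
functions in $\ell^2(\mathcal O,X)$ with mean zero.
Its modulus of convexity is bounded below independently of $n$, and
$\saut(F_n)$ acts linearly on it without nonzero fixed vectors.
Norm the space of cocycles by their values on the Nielsen transformations.
For large $n$, Theorem \ref{aut_theorem} shows that the coboundary map from
$X'$ to this Banach space is bijective.
Its inverse is therefore bounded, which is the required inequality.
\end{proof}

\section{Brin--Thompson groups}

Let $\Gamma$ be a group acting faithfully on a countable set $S$.
Let $\mathfrak C=\{0,1\}^\N$ and $Z=\mathfrak C^S$.
A {\it brick} in $Z$ is a set $\prod_su_s\mathfrak C$, where the $u_s$ are
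finite binary words, almost all empty.
Prefixing these words gives a {\it canonical} homeomorphism of $Z$ onto the
brick.
An element $\gamma\in\Gamma$ permutes the coordinates of $Z$, and we call the
resulting homeomorphism a {\it twist}.
A homeomorphism between two bricks is {\it basic} if it is a twist when both
are canonically identified with $Z$.
The {\it twisted Brin--Thompson group} $SV_\Gamma$ consists of the
homeomorphisms of $Z$ that are basic on each piece of a finite partition into
bricks.
If $\Gamma$ is trivial and $|S|=n$, this is Brin's group $nV$ \cite{Bri1}.
Belk and Zaremsky \cite{BelZar} proved that $SV_\Gamma$ is simple, that it is
finitely generated exactly when $\Gamma$ is finitely generated and has
finitely many orbits in $S$, and that in this case $\Gamma$ embeds
quasi-isometrically in it.

Throughout this section, $SV_\Gamma$ is finitely generated and $|S|\geq2$.
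We call the sets $\{i\}\times Z\subset\N\times Z$ {\it sheets}; a brick in
$\N\times Z$ is a brick in one sheet.
Let $G(I)$ be the group of piecewise basic homeomorphisms of $\N\times Z$
that are the identity outside $I\times Z$, and let $G$ be the union of these
groups.
The group $\sym$ permutes the sheets.
A nonempty finite union of sheets can be mapped onto $Z$ by a piecewise
canonical homeomorphism, so
\begin{equation}\label{self_similar}
G(I)\cong SV_\Gamma\quad\text{for every nonempty finite } I.
\end{equation}

Call an involution a {\it swap} if it exchanges two disjoint bricks by a basic
map and fixes everything else.
By subdividing, one sees that a conjugate of a swap is a product of swaps.
Since $G(I)$ is simple, it is generated by its swaps, and each of these
involves at most two sheets.
Hence $G$ is an indexed group, with $\T$ any finite generating set of
$G(\{1,2\})$ that is closed under $t\mapsto\bar t$.
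Note that $G^I$ is the pointwise stabilizer of $I\times Z$.

For $s\in S$, let $H_s(I)\subset G(I)$ be the copy of Thompson's group $V$
that acts by prefix replacement on the pair consisting of the sheet number
$i\in I$ and the $s$-th coordinate, leaving the other coordinates unchanged.
It contains $\sym(I)$.

\begin{Lemma}\label{generation}
The group $G$ is generated by the subgroups $H_s(\{i,j\})$ and the twists of
single sheets.
\end{Lemma}

\begin{proof}
Let $B$ be a brick in the sheet $i_0$, whose nonempty prefixes occur in the
coordinates $s_1,\dots,s_m$.
Choose distinct indices $i_1,\dots,i_m,k$, different from $i_0$.
Let $g_r\in H_{s_r}(\{i_{r-1},i_r\})$ be the swap which exchanges the sheet
$i_r$ with the part of the sheet $i_{r-1}$ where the $s_r$-th coordinate
begins with $u_{s_r}$.
Then $g=g_m\cdots g_1$ maps $B$ canonically onto the sheet $i_m$ and fixes
the sheet $k$ pointwise.
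So the canonical swap $(B,k)$ of $B$ with the sheet $k$ is
$g^{-1}(i_m\ k)g$, and it lies in the group generated by the $H_s(\{i,j\})$.
A swap of two bricks $B,B'$ has the form $(B',k)\tau(B,k)\tau^{-1}(B',k)$,
where $k$ is an unused index and $\tau$ is a twist of the sheet $k$.
\end{proof}

Assume now that $G$ has a limit action on $Y$.
The hypothesis $|S|\geq2$ enters through the next lemma.

\begin{Lemma}\label{bounded}
For every $s\in S$ and every finite $I$, the set $b(H_s(I))$ is bounded.
\end{Lemma}

\begin{proof}
Put $\eta=1-\delta_Y(1/2)<1$, and fix $d$ with $2\eta^{d-1}<1$.
Choose permutations $\sigma_1=1,\sigma_2,\dots,\sigma_d$ such that the sets
$I_r=\sigma_rI$ are disjoint.
For $h\in H_s(I)$, put $h_r=\sigma_rh\sigma_r^{-1}$.

Take $s'\neq s$, and a partition of $\mathfrak C$ into cylinders
$u_1\mathfrak C,\dots,u_d\mathfrak C$.
Map $I\times Z$ onto $(I_1\cup\dots\cup I_d)\times Z$ as follows: if the
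$s'$-th coordinate begins with $u_r$, delete this prefix and apply $\sigma_r$
to the sheet number.
Using one more sheet, extend this map to an element $c\in G$.
Since $h$ neither depends on nor changes the $s'$-th coordinate,
$$
chc^{-1}=h_1\cdots h_d\quad\text{for all } h\in H_s(I).
$$

Let $y_m=b(h_1)+\dots+b(h_m)$.
By property (ii), $y_d=b(h_1\cdots h_d)$, so that
\begin{equation}\label{conjugate}
\|y_d\|\leq\|b(h)\|+2\|b(c)\|.
\end{equation}
The projection $P_{I_1\cup\dots\cup I_m}$ sends both $y_{m+1}$ and
$(y_m+y_{m+1})/2$ to $y_m$.
Hence $\|y_m\|\leq\|y_{m+1}\|$ and $\|y_m\|\leq\|(y_m+y_{m+1})/2\|$.
Suppose that $\|y_d\|\leq2\|b(h)\|$.
Then $\|y_{m+1}-y_m\|=\|b(h)\|\geq\|y_{m+1}\|/2$, and uniform convexity gives
$\|y_m\|\leq\eta\|y_{m+1}\|$ for all $m<d$.
Thus $\|b(h)\|\leq2\eta^{d-1}\|b(h)\|$, that is, $b(h)=0$.
In the remaining case, \eqref{conjugate} gives $\|b(h)\|\leq2\|b(c)\|$.
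\end{proof}

Let $I_1,I_2,I_3$ be disjoint finite sets, each identified with a set $R$, so
that their union is $R\times\{1,2,3\}$.
Let $\widetilde H_s$ be the diagonal copy of $V$ in
$\prod_{r\in R}H_s(\{r\}\times\{1,2,3\})$.

\begin{Lemma}\label{mixing}
Let $z\in Y$ be fixed by $\pi(\widetilde H_s)$, and let $A$ be a finite set
disjoint from $I_1\cup I_2\cup I_3$.
Then $P_{A\cup I_1}z=P_Az$.
\end{Lemma}

\begin{proof}
Some $g\in\widetilde H_s$ maps $I_1\times Z$ onto $(I_1\cup I_2)\times Z$.
It conjugates $G^{A\cup I_1}$ onto $G^{A\cup I_1\cup I_2}$.
Hence $z'=P_{A\cup I_1\cup I_2}z$ equals $\pi(g)P_{A\cup I_1}z$, and so $z'$
has the same norm as $P_{A\cup I_1}z=P_{A\cup I_1}z'$.
By Lemma \ref{ergodic}, $z'=P_{A\cup I_1}z$.
Likewise $z'=P_{A\cup I_2}z$.
Therefore $z'\in Y_{A\cup I_1}\cap Y_{A\cup I_2}=Y_A$, and
$z'=P_Az'=P_Az$.
\end{proof}

\begin{Proposition}\label{bt_none}
The indexed group $G$ has no limit action.
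\end{Proposition}

\begin{proof}
Fix $s\in S$, and let $K=\{1,\dots,5\}$.
By Lemma \ref{bounded}, the closed convex hull of $b(H_s(K))$ contains a point
$w\in Y_K$ fixed by $H_s(K)$.
Since $\sym(K)$ fixes $w$, the components $w_i$, $i\in K$, are all equal to
one vector $v\in Y_1$.
The inequality of Proposition \ref{inequality} (a) passes to the closed
convex hull, and gives
\begin{equation}\label{nonnegative}
\ell(v)\geq0.
\end{equation}

For finite $I$, put $p_I=\sum_{i\in I}v^{(i)}$, and for $g\in G(I)$ put
$$
b'(g)=g\cdot p_I-p_I\in Y_I.
$$
This vector does not change when $I$ is enlarged, so $b'$ is a cocycle on
$G$.
It satisfies $b'(gh)=b'(g)+b'(h)$ for $g\in G(I)$ and $h\in G^I$.
Its zero set is a subgroup containing $\sym$.
We show in three steps that this subgroup is $G$.

First, $b'$ vanishes on $H_s(I)$ for $|I|\leq3$.
Indeed, let $A\subset K$ with $|A|\leq2$, and let $j\in K\setminus A$.
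Choose $I\subset K\setminus A$ with $|I|=3$ and $j\in I$.
By \eqref{affine_rules}, both $P_{I\cup A}w$ and $P_Iw$ are fixed by $H_s(I)$.
Their difference $z$ is therefore fixed by $\pi(H_s(I))$.
Lemma \ref{mixing}, with $|R|=1$ and $I_1=\{j\}$, gives $P_{Aj}z=P_Az$, that
is,
$$
P_{Aj}w=P_Aw+P_jw.
$$
It follows that $P_Iw=p_I$ for every $I\subset K$ with $|I|\leq3$.
This point is fixed by $H_s(I)$.
Conjugating by permutations, we obtain the claim for all $I$ with $|I|\leq3$.

Second, let $s'\neq s$ and $g\in H_{s'}(I_1)$, where $I_1$ is any finite set.
Take two more copies $I_2,I_3$ of $I_1$, all disjoint, and let $g_2,g_3$ be
the corresponding copies of $g$.
By the first step, $\widetilde H_s$ fixes $p=p_{I_1\cup I_2\cup I_3}$.
In the notation $R\times\{1,2,3\}$, the element $\tilde g=gg_2g_3$ acts on the
label in $R$ and the $s'$-th coordinate, while $\widetilde H_s$ acts on the
label in $\{1,2,3\}$ and the $s$-th coordinate.
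So they commute, and $\widetilde H_s$ also fixes $\tilde g\cdot p$.
Hence $\pi(\widetilde H_s)$ fixes
$$
\tilde g\cdot p-p=b'(g)+b'(g_2)+b'(g_3).
$$
Applying $P_{I_1}$, we get $b'(g)=0$ from Lemma \ref{mixing} with
$A=\emptyset$.

Third, let $I=\{1,2,3\}$, and let $\tau_i$ be the twist of the sheet $i$ by
$\gamma\in\Gamma$.
The element $\tilde\tau=\tau_1\tau_2\tau_3$ conjugates $H_s(I)$ onto
$H_{\gamma s}(I)$.
By the first two steps, both of these groups fix $p_I$.
So $H_{\gamma s}(I)$ fixes $p_I$ and $\tilde\tau\cdot p_I$, and its linear
part fixes $b'(\tau_1)+b'(\tau_2)+b'(\tau_3)$.
Applying $P_1$ and Lemma \ref{mixing}, we get $b'(\tau_1)=0$.

By Lemma \ref{generation}, $b'=0$.
In particular, every $t\in\T$ fixes $v^{(1)}+v^{(2)}$, and
Proposition \ref{inequality} (b) gives $\ell(v)=-1/2$.
This contradicts \eqref{nonnegative}.
\end{proof}

\begin{Theorem}\label{bt_theorem}
Suppose that $SV_\Gamma$ is finitely generated and $|S|\geq2$.
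Then every isometric action of $SV_\Gamma$ on a uniformly convex Banach space
has a fixed point.
In particular, this holds for $nV$ with $n\geq2$.
\end{Theorem}

\begin{proof}
If $SV_\Gamma$ acted on a uniformly convex space $X$ without a fixed point,
then by \eqref{self_similar} so would $G_N$, for every $N$.
This contradicts Theorem \ref{limit} and Proposition \ref{bt_none}.
\end{proof}

\begin{Remark}
By Proposition \ref{renorm}, the conclusion of Theorem \ref{bt_theorem}
extends to uniformly Lipschitz affine actions on spaces that have an
equivalent uniformly convex norm.
Letting a nontrivial finitely generated group $\Gamma$ act on $S=\Gamma$ by
translations gives the embedding statement made in the introduction.
\end{Remark}

\end{document}
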